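\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}

\title{Complex deformations of the torus:\\
Haefliger's classifying space and complex structures on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classifying space of framed holomorphic Haefliger structures of complex codimension $n$ is $(n+1)$-connected. This is the holomorphic counterpart of Thurston's theorem. It was known for $n=1$, while for $n\geq2$ the best bound was Adachi's $n$-connectivity. The proof represents homotopy classes by complex deformations of the real $n$-torus, and splits each deformation into two that extend across solid tori.

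Running the argument with a holomorphic parameter, we show that every class in the next homotopy group can be deformed to zero. As a consequence, two complex structures on an open manifold of real dimension at most six are joined by a smooth path of complex structures if and only if they are homotopic as almost complex structures.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{When can one complex structure on an open manifold be deformed into another?}

\noindent
An obvious necessary condition is that the two be homotopic as almost complex structures. For open manifolds (connected, non-compact, and without boundary), work of Gromov, Phillips, and Haefliger reduces the converse to homotopy theory~\cite{Phi69,Hae70,Hae71,Gro86}. Let $\Gamma_n$ be the groupoid of germs of biholomorphisms of $\C^n$, and let
\begin{equation}
F_n=B\overline{\Gamma}{}^{\,\C}_n=\operatorname{hofib}\big(B\Gamma_n\longrightarrow B\GL_n(\C)\big).
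\end{equation}
If $F_n$ is $m$-connected, then the converse holds on every open $2n$-manifold with the homotopy type of an $m$-dimensional complex.

Landweber proved that $F_n$ is $(n-1)$-connected~\cite{Lan74}, and Adachi that it is $n$-connected~\cite{Ada79}. For smooth foliations of codimension $n$, the corresponding space is $(n+1)$-connected by a theorem of Thurston~\cite{Thu74}, which relies on partitions of unity. Haefliger and Sithanantham obtained the holomorphic analogue for $n=1$~\cite{HS82}. For $n\geq2$, Adachi's bound has to our knowledge remained the best one. It is, for instance, the bound quoted in Samuelsen's recent work~\cite{Sam25} on the existence of complex structures on open $8$-manifolds.

\subsection*{Main results}

Two complex structures on $M$ are \emph{deformation equivalent} if they are the ends of a smooth path of complex structures on $M$. They are \emph{integrably homotopic} if, more strongly, such a path is induced by a transversely holomorphic foliation of $M\times[0,1]$ transverse to the slices.

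\begin{enumerate}
\item \emph{Connectivity.}
The space $F_n$ is $(n+1)$-connected for every $n\geq1$ (Theorem~\ref{thm:conn}).

\item \emph{Classification of complex structures.}
Let $M$ be an open $2n$-manifold with the homotopy type of an $m$-dimensional complex. Homotopy classes of almost complex structures on $M$ correspond bijectively to integrable homotopy classes of complex structures if $m\leq n+1$, and to deformation classes if $m\leq n+2$ (Theorem~\ref{thm:class}).
\end{enumerate}

Since always $m\leq 2n-1$, this answers the opening question for all open manifolds of dimension at most six (Corollary~\ref{cor:six}). Adachi's theorem gives the classification only for $m\leq n$, which does not cover all open $4$-manifolds.

\subsection*{Regluing and splitting}

Our starting point is the work of Maibach and Peltola~\cite{MP26}. The diffeomorphism group of the circle has no complexification, and they replace it by \emph{complex deformations}: holomorphic maps defined near the circle, which are only partially composable and act on Riemann surfaces by cutting and regluing. Their Virasoro uniformization theorem trades an infinitesimal regluing along an interior curve for deformations of the boundary. It does so by solving a Cousin problem for the vector field on the seam.

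We apply both ideas to the torus $\T=(S^1)^n\subset\C^n$. A family of totally real tori turns any class in $\pi_{n+1}(F_n)$ into a sum of regluings by small complex deformations of $\T$ (Proposition~\ref{prop:reduction}). A nonlinear Cousin problem trades each regluing for two others, each of which extends across a solid torus bounded by $\T$ (Proposition~\ref{prop:split}). These contribute nothing. The splitting thus takes the place of the partitions of unity.

No theorem of~\cite{MP26} is used in the proofs. The splitting is a variant of conformal welding and of Forstneri\v{c}'s lemma on Cartan pairs~\cite[Theorem~4.1]{For03}. The reduction to a torus follows the pattern of Thurston's argument~\cite{Thu74}.

\subsection*{Scope}

Bott's secondary classes show that $F_n$ is not $(2n+1)$-connected~\cite{Bot72}, so Theorem~\ref{thm:conn} is optimal for $n=1$. By analogy with the Haefliger--Thurston conjecture, one may ask whether $F_n$ is $2n$-connected. We do not settle this for $n\geq2$. For $n\geq3$ we show that every element of $\pi_{n+2}(F_n)$ can be deformed to zero, but not that it vanishes.

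Appendix~\ref{app} collects the definitions and the classical theorems that we use.

\section{Complex deformations of the torus}

Let $N=\mathbb{P}^1\times\C^{n-1}$, with the product of the Fubini--Study and Euclidean metrics. The torus $\T\subset\C^n\subset N$ bounds the two solid tori
\begin{equation}
Y^+=\{|z_1|\leq1\}\times(S^1)^{n-1},\qquad
Y^-=\big(\{|z_1|\geq1\}\cup\{\infty\}\big)\times(S^1)^{n-1},
\end{equation}
which we orient so that $\partial Y^\pm=\T$. For $\rho>0$, put
\begin{equation}
U_\rho=\{z\in\C^n \mid e^{-\rho}<|z_j|<e^{\rho}\text{ for all }j\}.
\end{equation}
Let $U^+_\rho\supset Y^+$ be obtained by dropping the lower bound on $|z_1|$. Let $U^-_\rho\supset Y^-$ be obtained by dropping the upper bound and allowing $z_1=\infty$.

We carry along $d\in\{0,1\}$ holomorphic parameters $t$, ranging over a disc $D\subset\C^d$ centered at $0$. The case $d=1$ is needed only in Section~\ref{sec:def}.

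\begin{definition}
A \emph{complex deformation} of $\T$ of width $\rho$ is a holomorphic map $\phi\colon U_\rho\times D\to N$, written $\phi_t(z)$. It is \emph{$\varepsilon$-small} if $\operatorname{dist}(\phi_t(z),z)<\varepsilon$ everywhere. It is $\varepsilon$-small \emph{of type $\pm$} if it extends holomorphically to $U^\pm_\rho\times D$ with the same bound.
\end{definition}

By the Cauchy estimates, a sufficiently small deformation is $C^1$-close to the identity on any smaller width. There it can be inverted and composed with other small deformations, separately for each $t$. Below, the width is decreased a bounded number of times, and ``small'' means that $\varepsilon$ is small in terms of the initial width.

\subsection{Splitting}

\begin{proposition}\label{prop:split}
For all $\rho,\varepsilon>0$ there is $\eta>0$ with the following property. For every $\eta$-small deformation $\phi$ of width $2\rho$, there are $\varepsilon$-small deformations $\alpha$ of type $-$ and $\beta$ of type $+$, both of width $\rho$, such that
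\begin{equation}\label{eq:split}
\phi\circ\alpha=\beta .
\end{equation}
If $\phi_t=\id$ for some value of $t$, then $\alpha_t=\beta_t=\id$ for that value.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the Banach space of bounded holomorphic maps $U_\rho\times D\to\C^n$. For $f\in\mathcal B$, let $\pi_+f$ and $\pi_-f$ be the parts of its Laurent series in $z_1$ with non-negative and negative exponents, respectively. Cauchy integrals over $|z_1|=e^{\pm\rho/2}$ bound $\pi_+f$ on $|z_1|\leq1$, and $\pi_-f$ on $|z_1|\geq1$, by a constant times $\|f\|$. Since $\pi_+f+\pi_-f=f$, both $\pi_\pm$ are bounded operators on $\mathcal B$. By the maximum principle, $\pi_\pm f$ extends to $U^\pm_\rho\times D$ with the same norm.

Write $\phi=\id+u$, so that $u=O(\eta)$ on $U_{2\rho}\times D$. Here and below, constants depend only on $\rho$ and $n$. Choose $r>0$ such that $U_{2\rho}$ contains the $2r$-neighborhood of $U_\rho$. On the ball $\|a\|\leq r$ in $\mathcal B$, consider the map
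\begin{equation}
a\longmapsto-\pi_-\big(u\circ(\id+a)\big).
\end{equation}
Its values have norm $O(\eta)$, and by the Cauchy estimates for $u$, its Lipschitz constant is $O(\eta)$. For small $\eta$, it therefore has a fixed point $a$, which lies in the range of $\pi_-$. With $b=\pi_+(u\circ(\id+a))$, we obtain
\begin{equation}
\phi\circ(\id+a)=\id+a+u\circ(\id+a)=\id+b .
\end{equation}
The map $\beta=\id+b$ is $O(\eta)$-small of type $+$. In the coordinate $w=1/z_1$, the first component of $\alpha=\id+a$ reads $w/(1+wa_1)$, so $\alpha$ is $O(\eta)$-small of type $-$. Finally, the iteration starting at $a=0$ acts on each value of $t$ separately, and remains zero where $u_t=0$.
\end{proof}

\subsection{Regluing along a labeled complex}\label{sec:labels}

Let $P$ be a finite CW complex of dimension at most two with a single vertex, whose $2$-cells are attached along words of length at most five in the oriented edges. Let $P_+$ and $P_-$ be subcomplexes of the $1$-skeleton, and put
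\begin{equation}\label{eq:K}
K=(\T\times P)\cup(Y^+\times P_+)\cup(Y^-\times P_-)\;\subset\;N\times P .
\end{equation}
We write $\pr\colon K\to N$ for the projection.

\begin{definition}
A \emph{labeling} $\phi$ assigns a small complex deformation $\phi_a$ to each edge $a$ of $P$. We require that $\phi_a$ be of type $\pm$ if $a\subset P_\pm$, and that the composition of the labels along the boundary word of each $2$-cell be the identity near $\T\times D$.
\end{definition}

A labeling defines a Haefliger structure $H(\phi)$ on $K$ for the groupoid $\Gamma_{n,d}$ of Appendix~\ref{app}. We build it from the structure of the trivial family $N\times\C^d$, cell by cell.
\begin{enumerate}
\item Over the vertex, pull back by the inclusion into $N$.
\item Over an edge $a$, pull back by the geodesic homotopy from the inclusion to $\phi_a|_{t=0}$. Identify the far end with the structure over the vertex by the germ of $\phi_a$.
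\item Over the boundary of a $2$-cell, transport all pieces to the first one by the partial products of the boundary word. The full product is the identity. Hence the structure there is pulled back by a single map to $N$, which is close to $\pr$. Extend this map over the cell by coning along geodesics.
\end{enumerate}
The maps to $N$ that are close to $\pr$ form a contractible set, also when prescribed on a subcomplex. Other choices of such maps therefore give concordant structures.

Parallel transport along short geodesics identifies the normal bundle of each piece with $\pr^*TN$. The derivatives of the gluing maps then become close to the identity. Linear interpolation yields an isomorphism
\begin{equation}\label{eq:normal}
\nu(H(\phi))\cong\pr^*TN ,
\end{equation}
canonical up to homotopy. In particular, $H(\phi)$ has the same normal bundle as $H(\id)=\pr^*(N\times\C^d)$. If $F_{n,d}$ is $(k-1)$-connected, $k\geq2$, we thus obtain a difference class (Appendix~\ref{app:diff})
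\begin{equation}\label{eq:delta}
\delta(\phi)=\delta\big(H(\id),H(\phi)\big)\in H^k\big(K;\pi_k(F_{n,d})\big).
\end{equation}
The construction is compatible with restriction to subcomplexes, and with collapsing edges whose label is the identity.

\section{Connectivity of the classifying space}

\subsection{Families of totally real tori}

Let $S$ be a point, $S^1$, or $S^2$. Given a triangulation of $S$ with ordered vertices, let $P_S$ be the complex obtained by identifying all the vertices. Over $\T$, the bundle $TN$ is framed by $\partial/\partial z_1,\dots,\partial/\partial z_n$. By~\eqref{eq:normal}, a labeling of $P_S$ therefore defines a \emph{framed} structure on $\T\times S$.

\begin{proposition}\label{prop:reduction}
Let $\dim S<n$, and let $g\colon\T\times S\to F_{n,d}$ be continuous. There are a width $\rho$ and a disc $D$ with the following property. For every $\varepsilon>0$, there are a triangulation of $S$ and an $\varepsilon$-small labeling $\phi$ of $P_S$ of width $\rho$, such that $g$ classifies the framed structure on $\T\times S$ defined by $\phi$.
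\end{proposition}

\begin{proof}
\emph{Step 1: A family of complex manifolds.}
Let $t\colon E\to\C^d$ be the graph of the structure classified by $g$, with central fiber $E_0\supset\T\times S$ (Appendix~\ref{app:h}). The manifold
\[
M=\T\times S\times\R^{n-\dim S}
\]
is open, parallelizable, and of dimension $2n$. The normal bundle of the foliation of $E_0$ is framed. By (H1), the projection $M\to\T\times S\subset E_0$ is therefore homotopic to a map transverse to the foliation.

Since $t$ is a submersion, this map extends to a map $\cX\to E$ over $\C^d$, where $\cX$ is a neighborhood of $M\times\{0\}$ in $M\times\C^d$. After shrinking $\cX$, the extension is transverse to the foliation of $E$. It makes $\cX$ a complex manifold on which $t$ is a holomorphic submersion. Let $X=t^{-1}(0)$. The framing gives a map
\[
u\colon\T\times S\longrightarrow\Fr(X)
\]
to the complex frame bundle, and $g$ classifies the framed structure induced by $u$.

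\emph{Step 2: Totally real tori.}
We have $T\T\otimes\C=T\C^n|_\T$, framed by the $\partial/\partial z_j$. So a map $\T\to\Fr(X)$ is the same as a map $\T\to X$ covered by a complex isomorphism from $T\T\otimes\C$ to $TX$. By (H2), after a homotopy, $u$ is given by the complexified differentials of a family $e_s\colon\T\to X$, $s\in S$, of totally real immersions. This is an open condition. By Grauert's theorem~\cite{Gra58}, we may assume that $e\colon\T\times S\to X$ is real-analytic.

If $d=1$, choose a real-analytic metric on $t^{-1}(\R)$, again by~\cite{Gra58}. The flow of $\nabla t/|\nabla t|^2$ extends $e$ to a real-analytic map $\T\times S\times(-r,r)\to\cX$ that commutes with $t$.

In either case, we now extend holomorphically in the variables $z$ and $t$. By compactness, we obtain $\rho>0$, a disc $D'$, and holomorphic maps
\begin{equation}
E_s\colon U_{2\rho}\times D'\longrightarrow\cX,\qquad s\in S,
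\end{equation}
which depend continuously on $s$. They commute with $t$ by the identity theorem. As $e_s$ is totally real, they are local biholomorphisms after decreasing $\rho$ and $D'$. The frames given by $u$ are the images of the $\partial/\partial z_j$ under the $E_s$.

\emph{Step 3: The labeling.}
Let $D$ be a disc with closure in $D'$. Near the closure of $U_\rho\times D$, the maps $E_s$ are injective on balls of a radius independent of $s$. Hence, for $s'$ close to $s$, there is a unique deformation $\phi_{s,s'}$ of width $\rho$ close to the identity with
\begin{equation}
E_{s'}=E_s\circ\phi_{s,s'} .
\end{equation}
It tends uniformly to the identity as the distance between $s$ and $s'$ tends to zero. By uniqueness, $\phi_{s,s'}\circ\phi_{s',s''}=\phi_{s,s''}$ near $\T\times D$.

Triangulate $S$ finely, and label the edge from $v$ to $v'$ by $\phi_{v,v'}$. Over each vertex $v$, the map $E_v$ identifies our structure with the one pulled back by $\T\subset N$. Over a simplex with first vertex $v$, it identifies our structure with the pullback by $(z,s)\mapsto\phi_{v,s}(z)|_{t=0}$. This map is close to $\pr$, and the frames are close to the $\partial/\partial z_j$. So our structure is one of those constructed in Section~\ref{sec:labels}, with the stated framing.
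\end{proof}

The framed structure $H(\id)$ on $\T\times S$ is pulled back from the contractible manifold $\C^n$ with its standard framing. Its classifying map is thus null-homotopic. Consequently, if $F_{n,d}$ is $(k-1)$-connected with $k=n+\dim S$, then
\begin{equation}\label{eq:eval}
g_*[\T\times S]=\big\langle\delta(\phi),[\T]\times[S]\big\rangle
\quad\text{in}\quad H_k(F_{n,d})=\pi_k(F_{n,d}).
\end{equation}

\subsection{The connectivity theorem}

\begin{theorem}\label{thm:conn}
The space $F_n=F_{n,0}$ is $(n+1)$-connected for all $n\geq1$. The same holds for $F_{n,1}$ if $n\geq2$.
\end{theorem}

\begin{proof}
The case $n=1$ is the theorem of~\cite{HS82}. Let $n\geq2$ and $F=F_{n,d}$.

We first show that $F$ is $n$-connected, which for $d=0$ recovers Adachi's theorem. The space $F$ is connected, because every framed structure on a point is induced by a point of the connected manifold $\Fr(\C^n)$. By Proposition~\ref{prop:reduction} with $S$ a point, every map $\T\to F$ is null-homotopic. For $1\leq k\leq n$, the torus $(S^1)^k$ is a retract of $\T$, so every map $(S^1)^k\to F$ is null-homotopic as well. For $k=1$, this gives $\pi_1(F)=0$. For $2\leq k\leq n$, precompose a map $S^k\to F$ with a map $(S^1)^k\to S^k$ of degree one. We see that its Hurewicz image vanishes, and hence $\pi_k(F)=0$ by induction.

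Now let $x\in\pi_{n+1}(F)=H_{n+1}(F)$. Using a map $\T\times S^1\to S^{n+1}$ of degree one, write $x=g_*[\T\times S^1]$. Proposition~\ref{prop:reduction} gives a small labeling $\phi$ of $P_{S^1}$, which is a wedge of loops $a_1,\dots,a_\ell$. We orient these along $S^1$, inverting labels where necessary. By~\eqref{eq:eval},
\begin{equation}\label{eq:x}
x=\sum_{i=1}^\ell\big\langle\delta(\phi),[\T]\times a_i\big\rangle .
\end{equation}
By Proposition~\ref{prop:split}, we have $\phi_{a_i}\circ\alpha_i=\beta_i$ with $\alpha_i$ of type $-$ and $\beta_i$ of type $+$. Enlarge $P_{S^1}$ to a complex $P$ by adding, for each $i$,
\begin{itemize}
\item a loop $b_i^-\subset P_-$ labeled $\alpha_i$,
\item a loop $b_i^+\subset P_+$ labeled $\beta_i$, and
\item a $2$-cell attached along $a_i\,b_i^-\,(b_i^+)^{-1}$.
\end{itemize}
This is again a labeling, so $\delta(\phi)$ extends to the complex $K$ of~\eqref{eq:K}. In $K$, the cycle $[\T]\times a_i$ is homologous to
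\begin{equation}
[\T]\times b_i^+-[\T]\times b_i^-
=\partial\big([Y^+]\times b_i^+-[Y^-]\times b_i^-\big).
\end{equation}
Each term of~\eqref{eq:x} therefore vanishes, and $x=0$.
\end{proof}

\begin{remark}
The framing of $TN$ along $\T$ extends over $Y^+$ but not over $Y^-$. This is why we work with difference classes, which only require two structures to have the same normal bundle.
\end{remark}

\section{Deformations of complex structures}\label{sec:def}

\subsection{The next homotopy group}

Elements of $\pi_k(F_n)$ are represented by framed structures on the $k$-disc that are trivial near the boundary. We call two elements \emph{deformation equivalent} if they are represented by the ends of a smooth family of such structures (Appendix~\ref{app:fam}). Smooth families can be concatenated, reversed, and placed side by side, and concordances are smooth families. Hence the elements deformation equivalent to zero form a subgroup $Z_k\subset\pi_k(F_n)$.

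\begin{proposition}\label{prop:deform}
For $n\geq3$, we have $Z_{n+2}=\pi_{n+2}(F_n)$.
\end{proposition}

\begin{proof}
Let $x\in\pi_{n+2}(F_n)$. By Theorem~\ref{thm:conn}, this is the first homotopy group that can be non-zero. Apply Proposition~\ref{prop:reduction} with $S=S^2$ and $d=0$, together with~\eqref{eq:eval}. We get a triangulation of $S^2$ and small labels $\phi_{ij}$ on its edges $a_{ij}$, $i<j$, such that
\[
x=\big\langle\delta(\phi),[\T]\times[S^2]\big\rangle .
\]
We shall scale the labels to the identity, and use the splitting to repair the relations on the triangles.

\emph{Step 1: A holomorphic family of labelings.}
For $|t|<2$, put $\phi^t_{ij}=\id+t(\phi_{ij}-\id)$. For each triangle $\tau=(i<j<k)$, the defect
\begin{equation}
\psi^t_\tau=(\phi^t_{ik})^{-1}\circ\phi^t_{ij}\circ\phi^t_{jk}
\end{equation}
is a small deformation depending holomorphically on $t$. It is the identity at $t=0$ and at $t=1$. Proposition~\ref{prop:split} gives $\psi_\tau^t\circ\alpha^t_\tau=\beta^t_\tau$, with $\alpha^t_\tau=\beta^t_\tau=\id$ at $t=0$ and at $t=1$.

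Let $P$ have the edges $a_{ij}$, together with loops $b^\pm_\tau\subset P_\pm$ for each triangle $\tau$. For each $\tau$, attach a $2$-cell, again denoted $\tau$, along
\[
a_{ij}\,a_{jk}\,b^-_\tau\,(b^+_\tau)^{-1}\,a_{ik}^{-1}.
\]
Labeling $a_{ij}$, $b^-_\tau$, $b^+_\tau$ by $\phi^t_{ij}$, $\alpha^t_\tau$, $\beta^t_\tau$ gives a labeling $\Phi^t$ of $P$ for each $t$. Let $\sum_\tau\epsilon_\tau\tau$ be the fundamental cycle of $S^2$. In $P$, its boundary is $\sum_\tau\epsilon_\tau(b^-_\tau-b^+_\tau)$. Therefore
\begin{equation}
c=\sum_\tau\epsilon_\tau\Big([\T]\times\tau-(-1)^n\big([Y^-]\times b^-_\tau-[Y^+]\times b^+_\tau\big)\Big)
\end{equation}
is an $(n+2)$-cycle in $K$. For each fixed $t\in[0,1]$, regard $\Phi^t$ as a labeling without parameter, and set
\begin{equation}
x_t=\big\langle\delta(\Phi^t),c\big\rangle\in\pi_{n+2}(F_n).
\end{equation}
All labels of $\Phi^0$ are the identity, so $x_0=0$. In $\Phi^1$, the loops $b^\pm_\tau$ carry the identity. Collapsing them takes $\Phi^1$ to $\phi$ and $c$ to $[\T]\times[S^2]$, so $x_1=x$.

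\emph{Step 2: The class of $x_t$ modulo $Z_{n+2}$ is locally constant.}
Fix $t_0\in[0,1]$, and take $t-t_0$ as the parameter. Then the family $\Phi^t$ and the constant family $\Phi^{t_0}$ define two $\Gamma_{n,1}$-structures on $K$. By~\eqref{eq:normal}, they have the same normal bundle. The space $F_{n,1}$ is $(n+1)$-connected by Theorem~\ref{thm:conn}. So their difference class is defined, and its value on $c$ is an element $y\in\pi_{n+2}(F_{n,1})$.

Concretely, one chooses a concordance between the two structures over the $(n+1)$-skeleton of $K$. Each $(n+2)$-cell then gives a framed structure on a sphere, and $y$ is the sum of these with the multiplicities prescribed by $c$. Represent $y$ by a framed $\Gamma_{n,1}$-structure on the disc, trivial near the boundary.

Only finitely many structures and concordances on compact spaces are involved. All of them can therefore be specialized to real $t$ near $t_0$ (Appendix~\ref{app:fam}). The specialized data compute the difference class of $H(\Phi^{t_0})$ and $H(\Phi^t)$. Hence the specialization $y_t$ of $y$ represents
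\[
\big\langle\delta\big(H(\Phi^{t_0}),H(\Phi^t)\big),c\big\rangle=x_t-x_{t_0}.
\]
The $y_t$ form a smooth family, and $y_{t_0}$ represents zero. Thus $x_t-x_{t_0}\in Z_{n+2}$ for $t$ near $t_0$.

Since $[0,1]$ is connected, we conclude that $x=x_1-x_0\in Z_{n+2}$.
\end{proof}

\subsection{Classification on open manifolds}

\begin{theorem}\label{thm:class}
Let $M$ be an open $2n$-manifold that is homotopy equivalent to a CW complex of dimension $m$. Consider the map sending a complex structure on $M$ to its homotopy class as an almost complex structure.
\begin{enumerate}
\item If $m\leq n+1$, it induces a bijection on integrable homotopy classes.
\item If $m\leq n+2$, it induces a bijection on deformation classes.
\end{enumerate}
\end{theorem}

\begin{proof}
By (H3), we must study lifts to $B\Gamma_n$ of the map $M\to B\GL_n(\C)$ defined by an almost complex structure. The obstructions to the existence of a lift lie in $H^{k+1}(M;\pi_k(F_n))$. By Theorem~\ref{thm:conn}, they vanish if $m\leq n+2$. The obstructions to a homotopy between two lifts lie in $H^k(M;\pi_k(F_n))$, and vanish if $m\leq n+1$. This proves the first statement, and surjectivity in the second.

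It remains to prove injectivity in the second statement. An open $2n$-manifold has the homotopy type of a complex of dimension at most $2n-1$, so the first statement covers $n\leq2$. Let $n\geq3$.

Let $J_0$ and $J_1$ be complex structures that are homotopic as almost complex structures, and let $H_0$ and $H_1$ be their Haefliger structures. The homotopy gives a complex isomorphism $\nu(H_0)\cong\nu(H_1)$. As a real automorphism of $TM$, it is homotopic to the identity. Transport these data to a simplicial complex $L\simeq M$ of dimension at most $n+2$. Represent
\[
\delta(H_0,H_1)\in H^{n+2}\big(L;\pi_{n+2}(F_n)\big)
\]
by a simplicial cochain $\sigma\mapsto x_\sigma$.

After a concordance, $H_0$ is trivial on a small disc inside each $(n+2)$-simplex $\sigma$. By Proposition~\ref{prop:deform}, we can insert in this disc a smooth family of framed structures that starts at the trivial one and ends at a representative of $x_\sigma$. Doing so for all $\sigma$ gives a smooth family from $H_0$ to a structure $H'$ with
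\[
\delta(H_0,H')=\delta(H_0,H_1).
\]
Thus $\delta(H',H_1)=0$. As $\dim L\leq n+2$, the structures $H'$ and $H_1$ are concordant, compatibly with the identification of their normal bundles.

Back on $M$, we have obtained a smooth family of Haefliger structures from $H_0$ to $H_1$. Its normal bundle is identified with $TM$ as a real bundle, tautologically at both ends. The graph of this family is a smooth family of transversely holomorphic foliations $(E_t,\mathcal F_t)$. It comes with maps $M\to E_t$ covered by isomorphisms from $TM$ to $\nu(\mathcal F_t)$, and at $t=0,1$ these maps are transverse to $\mathcal F_t$ and induce $J_0$ and $J_1$. By (H1) with a parameter, we can make all the maps transverse without changing the ends. Pulling back the transverse complex structures gives a smooth path of complex structures from $J_0$ to $J_1$.
\end{proof}

\begin{corollary}\label{cor:six}
Let $M$ be an open manifold of dimension at most six. Two complex structures on $M$ are deformation equivalent if and only if they are homotopic as almost complex structures. In dimension at most four, they are then also integrably homotopic.

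If $M$ is an oriented open $6$-manifold and $H^2(M;\Z)$ has no $2$-torsion, then $c_1$ is a bijection from the deformation classes of complex structures inducing the orientation to the integral lifts of $w_2(M)$.
\end{corollary}

\begin{proof}
We have $2n-1\leq n+2$ for $n\leq3$, and $2n-1\leq n+1$ for $n\leq2$. So Theorem~\ref{thm:class} gives the first part.

The map $\mathrm{SO}(6)/\mathrm{U}(3)=\mathbb{P}^3\to B\mathrm{U}(1)$ is $7$-connected. Hence homotopy classes of almost complex structures on an oriented $6$-manifold correspond to $\mathrm{Spin}^c$ structures. In the absence of $2$-torsion in $H^2(M;\Z)$, these correspond via $c_1$ to the integral lifts of $w_2(M)$.
\end{proof}

\appendix
\section{Haefliger structures}\label{app}

We refer to~\cite{Hae70,Hae71} for the general theory, which applies to any \'etale groupoid.

For $d\in\{0,1\}$, let $\Gamma_{n,d}$ be the \'etale groupoid with object space $\C^n$ whose arrows from $z$ to $z'$ are the germs at $(z,0)\in\C^n\times\C^d$ of biholomorphisms
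\[
(w,t)\longmapsto(\phi_t(w),t),\qquad\phi_0(z)=z'.
\]
Thus $\Gamma_{n,0}=\Gamma_n$. A \emph{$\Gamma_{n,d}$-structure} $H$ on a space $K$ is given by an open cover $(V_i)$, continuous maps $f_i\colon V_i\to\C^n$, and a continuous cocycle of arrows from $f_j$ to $f_i$. The derivatives of the germs $\phi_0$ define its \emph{normal bundle} $\nu(H)$, a complex bundle of rank $n$. A \emph{framing} is a trivialization of $\nu(H)$, and a \emph{concordance} is a structure on $K\times[0,1]$.

On a CW complex, concordance classes of structures are classified by $B\Gamma_{n,d}$. Those of framed structures are classified by the homotopy fiber $F_{n,d}$ of $B\Gamma_{n,d}\to B\GL_n(\C)$.

If $t\colon\cX\to\C^d$ is a holomorphic submersion with $n$-dimensional fibers, then $X=t^{-1}(0)$ carries a $\Gamma_{n,d}$-structure with normal bundle $TX$. Local biholomorphisms over $\C^d$ preserve these structures. A map $K\to\Fr(X)$ induces a framed structure on $K$. The \emph{trivial} framed structure is induced by a constant map to $\Fr(\C^n)$, with $\cX=\C^n\times\C^d$.

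\subsection{Graphs and $h$-principles}\label{app:h}

Let $K$ be a manifold. After a concordance, we may take the $f_i$ to be smooth. Gluing neighborhoods of the graphs of the maps $(f_i,0)$ in $V_i\times\C^{n+d}$ gives the \emph{graph} $E$ of the structure. It is a manifold that deformation retracts to $K$, with a transversely holomorphic foliation of complex codimension $n+d$ and a submersion $t\colon E\to\C^d$ constant on leaves. The fiber $E_0=t^{-1}(0)$ carries a $\Gamma_{n,d}$-structure, which restricts to the given one on $K\subset E_0$.

We use three classical theorems.
\begin{itemize}
\item[(H1)] \emph{Transversality} (Gromov, Phillips; see~\cite{Phi69,Hae71} and~\cite[Section~2.2]{Gro86}).
Let $M$ be an open manifold, and let $\mathcal F$ be a foliation of a manifold $E$. Taking differentials is a weak homotopy equivalence from the space of maps $M\to E$ transverse to $\mathcal F$ to the space of fiberwise surjective bundle maps $TM\to\nu(\mathcal F)$.

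This holds also in fibered form, where $(E,\mathcal F)$ depends smoothly on $t\in[0,1]$ (see~\cite[Sections~6.2 and~7.2]{EM02}). That is, a path of such bundle maps whose ends are differentials is homotopic, relative to its ends, to a path of differentials.

\item[(H2)] \emph{Totally real immersions} (Gromov; see~\cite[Section~2.4.5]{Gro86} and~\cite[Section~19.3]{EM02}).
Let $V$ be a real $n$-manifold and $X$ a complex $n$-manifold. Taking complexified differentials is a weak homotopy equivalence from the space of totally real immersions $V\to X$ to the space of bundle maps $TV\otimes\C\to TX$ that are complex isomorphisms on the fibers.

\item[(H3)] \emph{Classification} (Haefliger~\cite{Hae70,Hae71}; see also~\cite{Lan74}).
On an open $2n$-manifold $M$, integrable homotopy classes of complex structures correspond bijectively to homotopy classes of lifts of the tangent map $M\to B\GL_{2n}(\R)$ to $B\Gamma_n$.
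\end{itemize}

\subsection{Difference classes}\label{app:diff}

Suppose that $F_{n,d}$ is $(k-1)$-connected, $k\geq2$. Two structures $H$ and $H'$ on a CW complex $K$, together with an isomorphism of their normal bundles, give two lifts of one map $K\to B\GL_n(\C)$. These lifts are homotopic over the $(k-1)$-skeleton. The first obstruction to extending the homotopy is the primary difference
\[
\delta(H,H')\in H^k\big(K;\pi_k(F_{n,d})\big),
\]
see~\cite[Section~36]{Ste51}. The coefficients are untwisted, because $B\GL_n(\C)$ is simply connected.

This class is natural in $K$ and satisfies $\delta(H,H'')=\delta(H,H')+\delta(H',H'')$. It is the only obstruction if $\dim K\leq k$. If $H$ is the trivial framed structure and $H'$ is classified by $g\colon K\to F_{n,d}$, then $\delta(H,H')$ is the pullback under $g$ of the fundamental class of $F_{n,d}$.

\subsection{Smooth families and specialization}\label{app:fam}

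Consider the groupoid of germs of diffeomorphisms $(z,t)\mapsto(\phi_t(z),t)$ of $\C^n\times\R$ that are holomorphic in $z$. A \emph{smooth family} of $\Gamma_n$-structures on $K$ is a structure on $K\times[0,1]$ for this groupoid, whose $\R$-component is the projection to $[0,1]$. A concordance is the special case in which the cocycle does not depend on $t$. Families are concatenated after making them constant near their ends. For a manifold $K$, the graph construction yields a smooth family of transversely holomorphic foliations.

A $\Gamma_{n,1}$-structure on a finite complex $K$ can be \emph{specialized}. Extend it to a manifold that retracts to $K$, and form the graph $t\colon E\to\C$. As $K$ is compact and $t$ is a submersion, the inclusion $K\subset E_0$ extends to a family of maps $K\to E_t$ for small real $t$. Pulling back gives a smooth family of $\Gamma_n$-structures, unique up to concordance for small $t$. Framings and concordances specialize in the same way. A structure that is trivial near a subcomplex has a specialization that is trivial there.

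\begin{thebibliography}{Ada79}

\bibitem[Ada79]{Ada79}
M.~Adachi.
Construction of complex structures on open manifolds.
\emph{Proc. Japan Acad. Ser. A}, 55:222--224, 1979.

\bibitem[Bot72]{Bot72}
R.~Bott.
On the Lefschetz formula and exotic characteristic classes.
In \emph{Symposia Mathematica X}, pages 95--105. Academic Press, 1972.

\bibitem[EM02]{EM02}
Y.~Eliashberg and N.~Mishachev.
\emph{Introduction to the $h$-principle}.
American Mathematical Society, 2002.

\bibitem[For03]{For03}
F.~Forstneri\v{c}.
Noncritical holomorphic functions on Stein manifolds.
\emph{Acta Math.}, 191:143--189, 2003.

\bibitem[Gra58]{Gra58}
H.~Grauert.
On Levi's problem and the imbedding of real-analytic manifolds.
\emph{Ann. of Math.}, 68:460--472, 1958.

\bibitem[Gro86]{Gro86}
M.~Gromov.
\emph{Partial differential relations}.
Springer, 1986.

\bibitem[Hae70]{Hae70}
A.~Haefliger.
Feuilletages sur les vari\'et\'es ouvertes.
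\emph{Topology}, 9:183--194, 1970.

\bibitem[Hae71]{Hae71}
A.~Haefliger.
Homotopy and integrability.
In \emph{Manifolds--Amsterdam 1970}, Lecture Notes in Math. 197, pages 133--163. Springer, 1971.

\bibitem[HS82]{HS82}
A.~Haefliger and K.~Sithanantham.
A proof that $B\overline{\Gamma}{}^{\,\C}_1$ is $2$-connected.
\emph{Contemp. Math.}, 12:129--139, 1982.

\bibitem[Lan74]{Lan74}
P.~S. Landweber.
Complex structures on open manifolds.
\emph{Topology}, 13:69--75, 1974.

\bibitem[MP26]{MP26}
S.~Maibach and E.~Peltola.
Complex deformations of the circle: Group cohomology and Virasoro uniformization.
Preprint, arXiv, 2026.

\bibitem[Phi69]{Phi69}
A.~Phillips.
Foliations on open manifolds, II.
\emph{Comment. Math. Helv.}, 44:367--370, 1969.

\bibitem[Sam25]{Sam25}
F.~Samuelsen.
On the homology of $B\Gamma_n^{\C}$ and its application to complex structures on open manifolds.
Preprint, arXiv:2504.10610, 2025.

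\bibitem[Ste51]{Ste51}
N.~Steenrod.
\emph{The topology of fibre bundles}.
Princeton University Press, 1951.

\bibitem[Thu74]{Thu74}
W.~Thurston.
Foliations and groups of diffeomorphisms.
\emph{Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\end{thebibliography}

\end{document}
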